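# Admissibility and Recurrence in Discrete Parameter Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a parameter takes finitely many values, no estimator has a smaller error probability than the maximum likelihood estimator (MLE) at every point. We determine when this remains true for infinitely many values. For a Gaussian mean in an arbitrary locally finite set $\Theta\subset\mathbb R^d$, the MLE is admissible under zero–one loss if and only if an explicit diffusion, built from the distance to $\Theta$, is recurrent. The criterion extends to a characterization of all admissible estimators that stay close to the data. We also find the size of the possible improvement. For separated parameter sets, the factor by which the error probability at one point can be reduced, at no cost elsewhere, is asymptotically the return probability of a random walk. For three integer means it is Pólya's constant $0.3405\ldots$ We then treat location families on lattices and integer Poisson means. In the Poisson case the answer depends on the parity of the sample size.

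## 1. Introduction

Many parameters are known in advance to be integers, lattice points or members of a list of signals. The natural risk is then the probability of choosing the wrong value, and the natural estimator is the MLE. The subject began with Hammersley [13], who studied a normal and a Poisson mean restricted to the integers. Khan [16] proved that Hammersley's estimator of one integer normal mean is admissible and minimax under zero–one loss; see also [10]. Teunissen [24] showed that integer least squares has the largest success probability among translation equivariant integer estimators. Choirat and Seri [7] developed a general theory for finite parameter spaces. They showed that the MLE is then admissible, so that no estimator is superefficient with respect to it (their Propositions 9 and 11).

For continuous parameters there is a much more complete theory. Stein [22] discovered that the sample mean is inadmissible in dimension three. Brown [6] proved that a generalized Bayes estimator of a normal mean with bounded quadratic risk is admissible exactly when an associated diffusion is recurrent. Johnstone [14] obtained an analogue for a Poisson mean, and Eaton [9] gave a general sufficient condition in terms of Markov chains. Brown [5] and Joshi [15] showed that shrinkage also helps under losses of zero–one type. This already suggests inadmissibility on lattices of dimension at least three, since one can round a shrinkage estimator. Such an argument gives no converse, no criterion for irregular sets and no optimal constant. Blackwell [3] gave examples of inadmissible invariant estimators with discrete data.

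To our knowledge, no counterpart of Brown's theorem is available for discrete parameters, and the amount by which their MLE can be improved has not been determined. This paper addresses both questions. Section 2 lists some models to which the results apply. Section 3 contains the main theorem, a recurrence criterion for Gaussian models that requires no periodicity, separation or density of the parameter set. In Section 4 we identify the largest possible gain with an effective conductance, with a constant that is sharp in large samples, and we examine non-Gaussian data. All proofs are in Section 5.

## 2. Examples of Infinite Discrete Parameter Models

**Example 1 (Integer normal means).** The observations are i.i.d. $N(\theta,\sigma^2I_d)$ with $\theta\in\mathbb Z^d$ or $\theta\in\mathbb N^d$. The MLE rounds each coordinate of the sample mean to the nearest allowed integer. Hammersley's model is the case $\Theta=\mathbb Z$.

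**Example 2 (Integer least squares).** In satellite positioning one observes a Gaussian vector with known covariance and unknown mean in $\mathbb Z^d$ [24]. A linear change of variables gives white noise and a mean in a lattice. The MLE is the closest lattice point.

**Example 3 (Infinite constellations).** An arbitrary discrete set of signals in $\mathbb R^d$ is used on a Gaussian channel [20]. The MLE is the nearest neighbor decoder. The set may have dense clusters and arbitrarily large holes.

**Example 4 (Integer Poisson means).** The observations have independent Poisson coordinates with positive integer means. The case $d=1$ is Hammersley's second model.

## 3. Admissibility in Discrete Parameter Models

### 3.1 Definitions, assumptions and preliminary results

**A1.** The set $\Theta$ is countable and has at least two points. The data have strictly positive densities $f_\theta$ with respect to a $\sigma$-finite measure $\mu$.

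An *estimator* $\delta$ chooses $\theta$ with probability $\delta_\theta(x)$ when $x$ is observed. Its risk is $\mathcal R(\delta,\theta)=1-\int\delta_\theta f_\theta\,d\mu$. The *gain* available at $\theta_0$ is

$$G(\delta,\theta_0)=\sup\{\mathcal R(\delta,\theta_0)-\mathcal R(\delta',\theta_0):\ \mathcal R(\delta',\theta)\le\mathcal R(\delta,\theta)\text{ for all }\theta\}.$$

Thus $\delta$ is admissible if and only if $G(\delta,\cdot)\equiv0$. For summable $\pi\ge0$, the *regret* of $\delta$ is

$$\Delta(\pi)=\int\Big[\max_\theta\pi_\theta f_\theta-\sum_\theta\delta_\theta\pi_\theta f_\theta\Big]d\mu .$$

Given weights $w_\theta>0$, not necessarily summable, we call $\delta$ a *posterior mode for $w$* if, for almost every $x$, it only chooses maximizers of $w_\theta f_\theta(x)$. The MLE $\hat\theta$ corresponds to $w\equiv1$.

The next two statements are versions of the classical conditions of Blyth [4] and Stein [21].

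**Proposition 1.** *Under A1, $G(\delta,\theta_0)=\inf\Delta(\pi)$ over summable $\pi\geq0$ with $\pi_{\theta_0}=1$. The infimum may be restricted to finitely supported $\pi$. The supremum defining $G$ is attained, and every estimator is matched or improved by an admissible one.*

**Proposition 2.** *Under A1, an admissible estimator whose risk is less than one at every point is a posterior mode for some weights $w$.*

### 3.2 The Gaussian model

**A2.** The set $\Theta\subset\mathbb R^d$ has at least two points, and finitely many in every bounded set. The observations $Y_1,\dots,Y_n$ are i.i.d. $N(\theta,\sigma^2I_d)$ with $\sigma$ known.

By sufficiency we consider estimators based on the sample mean $X\sim N(\theta,\tau^2I_d)$, where $\tau^2=\sigma^2/n$. Put

$$r(x)=\operatorname{dist}(x,\Theta),\qquad \omega_w(x)=\frac{\sup_\theta w_\theta\, e^{-|x-\theta|^2/(2\tau^2)}}{1+r(x)^2}.$$

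An estimator is *local* if, for some constant $L_0$, it never chooses a point $\theta$ with $|\theta-x|>L_0(1+r(x))$. The MLE is always local.

A continuous function $\omega>0$ is *recurrent* if

$$\inf\Big\{\int\omega|\nabla h|^2dx:\ h\text{ Lipschitz with compact support},\ h\ge1\text{ on a given ball}\Big\}=0,$$

and *transient* otherwise. The choice of ball is immaterial, and the property is equivalent to recurrence of the diffusion with generator $\omega^{-1}\operatorname{div}(\omega\nabla)$; see [11]. Recurrence of $\omega$ implies recurrence of every $\omega'\le C\omega$. A radial function $\omega(|x|)$ is recurrent if and only if $\int^\infty t^{1-d}\omega(t)^{-1}dt=\infty$.

**Theorem 1.** *Assume A2, and let $\delta$ be a local posterior mode for $w$.*

*(i) If $\omega_w$ is recurrent, then $\delta$ is admissible.*

*(ii) If $\omega_w$ is transient, then some admissible nonrandomized estimator has strictly smaller risk than $\delta$ at every point of $\Theta$.*

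*Consequently, a local estimator with risk less than one at every point is admissible if and only if it is a posterior mode for weights $w$ with $\omega_w$ recurrent. In particular, the MLE is admissible if and only if*

$$\frac{\exp\{-n\operatorname{dist}(x,\Theta)^2/(2\sigma^2)\}}{1+\operatorname{dist}(x,\Theta)^2}\tag{1}$$

*is recurrent.*

**Remark 1.** (i) Brown's diffusion is built from the marginal density. Here the mixture is replaced by a maximum, and the factor $(1+r^2)^{-1}$ appears. Locality plays the part of his bounded risk condition. We make no claim about nonlocal estimators.

(ii) Requiring risk less than one loses no generality. Points that $\delta$ almost never chooses can be deleted from $\Theta$ without affecting its admissibility. Indeed, any probability that a competitor spends on such points can be moved to a remaining point, with a strict gain there.

**Corollary 1.** *Assume A2.*

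*(i) If $d\le2$, the MLE is admissible for every $\Theta$ and every $n$.*

*(ii) If $d\ge3$ and $r$ is bounded on a nonempty open cone, the MLE is inadmissible for every $n$. This includes $\mathbb N^d$ and all lattices of rank $d$.*

*(iii) If the MLE is admissible, it remains so when $n$ is increased or $\Theta$ is replaced by a subset.*

*(iv) If $r$ is bounded, an estimator with $\sup_\theta\mathcal R(\delta,\theta)<1$ is admissible if and only if it is a posterior mode for weights $w$ with $\omega_w$ recurrent.*

**Example 5 (A critical sample size).** Let $d\ge3$ and $b>0$. Remove from $\mathbb Z^d$ the shells $2^k<|\theta|<2^k+b\sqrt k$, $k\ge1$. On $2^k\le|x|<2^{k+1}$, the function (1) is radial up to a factor $e^{O(\sqrt k)}$. This range contributes

$$e^{O(\sqrt k)}\big[2^{-k(d-2)}+2^{-k(d-1)}e^{nb^2k/(8\sigma^2)}\big]$$

to the integral test. So the MLE is inadmissible when $nb^2<8\sigma^2(d-1)\log2$, and admissible when the reverse strict inequality holds.

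## 4. Efficiency and Superefficiency

### 4.1 The size of the gain

**A3.** Distinct points of $\Theta$ are at distance at least $a>0$.

For $\theta\ne\theta'$, let $p(\theta,\theta')=\Phi(-|\theta-\theta'|/(2\tau))$. This is the error probability of the MLE when only these two values are possible. Put $c(\theta)=\sum_{\theta'\neq\theta}p(\theta,\theta')$. Consider the random walk on $\Theta$ that jumps from $\theta$ to $\theta'$ with probability $p(\theta,\theta')/c(\theta)$. Let $\mathsf{ret}(\theta)$ be the probability that the walk started at $\theta$ ever returns there.

**Theorem 2.** *Under A2 and A3, there is a constant $K\geq 1$, depending only on $d$ and $a/\tau$ and tending to $1$ as $a/\tau\to\infty$, such that for every $\theta_0\in\Theta$*

$$K^{-1}\le\frac{\mathcal R(\hat\theta,\theta_0)}{c(\theta_0)}\le1,$$

$$K^{-1}c(\theta_0)\,[1-\mathsf{ret}(\theta_0)]\le G(\hat\theta,\theta_0)\le Kc(\theta_0)\,[1-\mathsf{ret}(\theta_0)].$$

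*In particular, for every $n$, the MLE is admissible if and only if this walk is recurrent.*

Let $\mathsf{eff}_n(\theta_0)$ be the smallest value of $\mathcal R(\delta,\theta_0)/\mathcal R(\hat\theta,\theta_0)$ among estimators $\delta$ that are nowhere worse than the MLE at sample size $n$.

**Corollary 2.** *Under A2 and A3, $\mathsf{eff}_n(\theta_0)-\mathsf{ret}(\theta_0)\to0$ as $n\to\infty$, uniformly in $\theta_0$ and in the sets $\Theta$ satisfying A3. If $\Theta$ is a lattice, $\mathsf{eff}_n(\theta_0)$ converges to the return probability of the walk whose steps are uniform on the shortest nonzero lattice vectors.*

For $\Theta=\mathbb Z^3$ the limit is $0.3405\ldots$ [25]. Thus, in large samples, about 66% of the errors made at any chosen point can be eliminated without raising the error probability anywhere, and no more than that. The superefficiency that is impossible on finite parameter spaces [7] therefore occurs in Example 1, and it does not fade as $n$ grows.

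**Remark 2.** The following heuristic explains the constant; it is not used in the proofs. The weights $w=h^2$ multiply the probability of mistaking $\theta$ for $\theta'$ by roughly $h(\theta')/h(\theta)$. An improvement everywhere thus corresponds to a function $h$ that is superharmonic for the walk, much as in Stein [23]. The best choice is the probability of hitting $\theta_0$. The improved estimators in our proofs come from Proposition 1 and are not given in closed form.

### 4.2 Non-Gaussian models

**A4.** The set $\Theta$ is a lattice of rank $d$ in $\mathbb R^d$. The observations $Y_1,\dots,Y_n$ are i.i.d. with density $f(y-\theta)$, where $f$ is positive, locally Lipschitz and vanishes at infinity. The MLE breaks ties lexicographically.

Write $f_\theta$ for the joint density. For $z\in\Theta\setminus\{0\}$, the quantity

$$\beta(z)=\sup_{0<t\le1}t^{-1}\,\mathbb P_z\big(\hat\theta=0,\ f_z\ge(1-t)f_0\big)$$

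measures the frequency of near ties.

**Theorem 3.** *Assume A4, and let $n$ be arbitrary.*

*(i) If $d\ge3$, the MLE is inadmissible.*

*(ii) If $d\le2$ and $\sum_z|z|^2\beta(z)<\infty$, the MLE is admissible. The condition holds whenever $-\log f$ is strongly convex.*

With discrete data, dimension three loses its special role.

**Theorem 4.** *Let $Y_1,\dots,Y_n$ be i.i.d. vectors with independent Poisson coordinates and mean $\theta\in\{1,2,\dots\}^d$. If $n$ is odd, the MLE is admissible for every $d$. If $n$ is even, it is admissible if and only if $d=1$.*

For even $n$ the inadmissibility comes from likelihoods that are almost exactly tied, a mechanism in the spirit of Blackwell [3]. Gutmann [12] showed that Stein's paradox is impossible for finite sample spaces. Here the sample space is countable, and the paradox already appears with two coordinates.

## 5. Proofs

The letters $c$ and $C$, without an argument, denote positive constants that may change from line to line.

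### Proof of Proposition 1

Put $s_\theta(\delta)=\int\delta_\theta f_\theta\,d\mu$. The families $(\delta_\theta)$ with $\delta_\theta\ge0$ and $\sum\delta_\theta\le1$ form a convex set that is compact for the product of the weak$^*$ topologies of $L^\infty(\mu)$. Each $s_\theta$ is continuous, and each such family can be completed to an estimator without decreasing any $s_\theta$. Hence

$$\mathcal S=\{s\in\mathbb R^\Theta: s\le s(\delta')\text{ for some estimator }\delta'\}$$

is closed and convex, and the supremum defining $G$ is attained. Maximizing $\sum\varepsilon_\theta s_\theta(\delta')$ subject to $s(\delta')\ge s(\delta)$, for a positive summable $\varepsilon$, gives an admissible estimator.

If $s(\delta')\ge s(\delta)$ and $\pi_{\theta_0}=1$, then

$$s_{\theta_0}(\delta')-s_{\theta_0}(\delta)\le\sum\pi_\theta[s_\theta(\delta')-s_\theta(\delta)]\le\Delta(\pi).$$

Conversely, let $\gamma>G(\delta,\theta_0)$. Then $s(\delta)+\gamma\mathbf 1_{\theta_0}\notin\mathcal S$, so a continuous linear functional $\pi$ on $\mathbb R^\Theta$ strictly separates this point from $\mathcal S$. Such a functional has finite support, and $\pi\ge0$ because $\mathcal S$ is closed downwards. The separation reads $\gamma\pi_{\theta_0}>\Delta(\pi)\ge0$. Dividing by $\pi_{\theta_0}$ completes the proof. ∎

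### Proof of Proposition 2

Take $\pi^k$ with $\pi^k_{\theta_0}=1$ and $\Delta(\pi^k)\to0$. For all $\theta,\theta'$,

$$\int\delta_\theta\,(\pi^k_{\theta'}f_{\theta'}-\pi^k_\theta f_\theta)_+\,d\mu\le\Delta(\pi^k).$$

With $\theta=\theta_0$ this bounds each sequence $\pi^k_{\theta'}$, because $\int\delta_{\theta_0}f_{\theta'}\,d\mu>0$. Along a subsequence, $\pi^k\to w$ pointwise. Fatou's lemma gives $w_\theta f_\theta\ge w_{\theta'}f_{\theta'}$ almost everywhere on $\{\delta_\theta>0\}$. Taking $\theta'=\theta_0$ shows that $w_\theta>0$. ∎

### Proof of Theorem 1

Rescale so that $\tau=1$, and set

$$g_\theta(x)=w_\theta e^{-|x-\theta|^2/2},\qquad m=\sup_\theta g_\theta,\qquad \ell(x)=\frac1{1+r(x)} .$$

Since $\omega_w$ is comparable to $m\ell^2$, we work with $\mathcal E(h)=\int m\ell^2|\nabla h|^2$.

Ties lie in countably many hyperplanes, so $\delta$ is almost everywhere a map $T:\mathbb R^d\to\Theta$. The function $\psi(x)=\log m(x)+|x|^2/2$ is a supremum of affine functions. It is finite almost everywhere, hence everywhere, and $\nabla\psi=T$ almost everywhere. Put

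$$D(x,e)=\psi(x+e)-\psi(x)-\langle T(x),e\rangle\ge0 .$$

For finitely supported $u\ge0$ on $\Theta$, define

$$\rho=\frac{\max_\theta u_\theta g_\theta}{m},\qquad U=u\circ T,\qquad q=\rho-U\ge0 .$$

Up to the Gaussian normalizing constant, $\Delta(uw)=\int mq$. We compare this integral with $\mathcal E$ in both directions. Statements involving $T$ hold almost everywhere, and $\operatorname{av}_B$ denotes the average over $B$.

**Step 1: local estimates.** When a center $z$ is fixed, we write $\ell=\ell(z)$ and $B_z=B(z,\ell)$. The function $1/\ell(\cdot)$ is $1$-Lipschitz and at least $1$. By locality, $|\nabla\log m(x)|=|T(x)-x|\le L_0/\ell(x)$. Hence, for each fixed $k$,

$$\ell(x)\asymp\ell,\qquad m(x)\asymp m(z),\qquad |T(x)-z|\le C/\ell\qquad\text{on }B(z,k\ell),\tag{2}$$

uniformly in $z$. Fubini's theorem then gives, for $F\ge0$,

$$\int\operatorname{av}_{B_z}F\,dz\asymp\int F .\tag{3}$$

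For $|e|\le k\ell$ we have

$$\int_{B_z}[D(x,e)+D(x+e,-e)]\,dx=\int_{B_z}\langle T(x+e)-T(x),e\rangle\,dx\le C|e|^2\ell^{d-2}.\tag{4}$$

Indeed, the middle term is the difference of the integrals of $\langle T-z,e\rangle$ over $B_z+e$ and over $B_z$. The symmetric difference of these balls has volume at most $C|e|\ell^{d-1}$, and (2) applies.

**Step 2: the regret controls an energy.** Let $u_{\theta_0}=1$. Fix $z$, and put $S=\operatorname{ess\,sup}_{B_z}U$ and $\bar q=\operatorname{av}_{B_z}q$. For $x,y\in B_z$, (2) gives $g_{T(x)}(y)\ge c\,m(x)\ge c\,m(y)$. Therefore

$$S\le C\rho(y)\qquad\text{for }y\in B_z.\tag{5}$$

Suppose that $x,x+e\in B_z$. Since $g_{T(x+e)}(x)/m(x)=e^{-D(x+e,-e)}$, we have

$$U(x)+q(x)\ge U(x+e)\,[1-D(x+e,-e)].$$

Exchanging the two points and combining the inequalities gives

$$|U(x+e)-U(x)|\le q(x)+q(x+e)+S\,[D(x,e)+D(x+e,-e)].$$

Let $I(e)$ be the integral of the left side over $B_z\cap(B_z-e)$. By (4), $I(e)\le C\ell^d(\bar q+S|e|^2/\ell^2)$. Splitting $e$ into $N$ equal steps, which stay in the convex set $B_z$, we obtain for $|e|\le2\ell$

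$$I(e)\le NI(e/N)\le C\ell^d(N\bar q+S/N).$$

If $0<\bar q\le S$, take $N=\lceil\sqrt{S/\bar q}\,\rceil$. If $\bar q=0$, let $N\to\infty$. If $\bar q>S$, use the trivial bound $I(e)\le C\ell^dS$. In every case $I(e)\le C\ell^d\sqrt{S\bar q}$. Integration over $e$ yields

$$\operatorname{av}_{B_z}\big|U-\operatorname{av}_{B_z}U\big|\le C\sqrt{S\bar q}.\tag{6}$$

Now smooth $\rho$. Let $\kappa(y)$ be the probability density proportional to $(1-|y|^2)_+^2$, and put

$$k(z,x)=\ell(z)^{-d}\kappa\Big(\frac{x-z}{\ell(z)}\Big),\qquad \bar\rho(z)=\int k(z,x)\rho(x)\,dx .$$

The function $\bar\rho$ is positive and locally Lipschitz. We have $|\nabla\ell|\le1$ and $\kappa+|\nabla\kappa|\le C\sqrt\kappa$. So, for almost every $z$,

$$|\nabla_zk|\le C\ell^{-1-d/2}\sqrt k,\qquad\int\nabla_zk\,dx=0 .$$

Write $\rho=U+q$. Apply (6) to the first term and Cauchy–Schwarz to the second. Then

$$|\nabla\bar\rho(z)|\le\frac C\ell\Big[\sqrt{S\bar q}+\Big(\bar q\int kq\,dx\Big)^{1/2}\Big]\le\frac C\ell\sqrt{\bar\rho(z)\,\bar q},$$

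where the last inequality uses (5) and $q\le\rho$. Thus $H=\sqrt{\bar\rho}$ satisfies $m\ell^2|\nabla H|^2\le C\operatorname{av}_{B_z}(mq)$ at $z$. By (3),

$$\mathcal E(H)\le C\Delta(uw),\qquad \int m\ell^2H^2\le C\int m\rho<\infty .$$

Since $\rho\ge g_{\theta_0}/m$, we have $H\ge c_0$ on the unit ball, with $c_0>0$ independent of $u$. Multiply $H/c_0$ by compactly supported cutoffs that equal one on the unit ball and whose gradients tend uniformly to zero. It follows that the infimum in the definition of recurrence is at most $Cc_0^{-2}\Delta(uw)$.

If $\omega_w$ is transient, Proposition 1 therefore gives $G(\delta,\theta_0)>0$ for every $\theta_0$. A mixture of the corresponding improvements is strictly better than $\delta$ at every point. It can be replaced by an admissible estimator, which is a posterior mode by Proposition 2 and hence nonrandomized almost everywhere. This proves (ii).

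**Step 3: an energy controls the regret.** Let $h\ge0$ be Lipschitz with compact support and $h\ge1$ on $B(\theta_0,1)$. Put

$$v(y)=\operatorname{av}_{B(y,1)}h,\qquad u_\theta=v(\theta)^2 .$$

Then $u$ has finite support and $u_{\theta_0}\ge1$. We prove that $\Delta(uw)\le C\mathcal E(h)$. By Proposition 1, this implies (i).

Define

$$J(z)=\ell^{2-d}\int m(y)\Big(1+\frac{|y-z|}\ell\Big)^{-d-3}|\nabla h(y)|^2dy .$$

We have $\ell\le\ell(y)(1+|y-z|/\ell)$. Moreover,

$$\int\ell(z)^{-d}\Big(1+\frac{|y-z|}{\ell(z)}\Big)^{-d-1}dz\le C,$$

because $\ell(z)\asymp\ell(y)$ when $|y-z|\le1$, and the integrand is at most $|y-z|^{-d-1}$ otherwise. Hence $\int J\le C\mathcal E(h)$. By (3), it suffices to prove

$$\operatorname{av}_{B_z}(mq)\le CJ(z).\tag{7}$$

Fix $z$, and put $J=J(z)$, $A=\sqrt{J/m(z)}$ and $b=\operatorname{av}_{B_z}h$.

*Claim (a). For all $x\in B_z$ and $\theta\in\Theta$, $\ g_\theta(x)(v(\theta)-b)^2\le CJ$.*

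Let $R=|\theta-z|$, so that $1/\ell\le1+R$. For $0\le s\le R$, let $z_s$ be the point at distance $s$ from $z$ on the segment towards $\theta$. We first show that

$$m(y)\ge c\,g_\theta(x)\,e^{s/(8\ell)}\qquad\text{for }y\in B(z_s,\ell).\tag{8}$$

For $s\le4\ell$ this follows from (2). If $s>4\ell$, then $R>1$, since $R\le1$ would force $s\le1\le2\ell$. Thus $R\ge1/(2\ell)$, and

$$|x-\theta|^2-|y-\theta|^2\ge(R-\ell)^2-(R-s+\ell)^2=(s-2\ell)(2R-s)\ge\frac{s}{4\ell}.$$

Together with $m(y)\ge g_\theta(y)$, this proves (8).

Let $b'=\operatorname{av}_{B(\theta,\ell)}h$. Integrating along the segment and using Cauchy–Schwarz,

$$(b'-b)^2\le16\ell\int_0^Re^{s/(16\ell)}\operatorname{av}_{B(z_s,\ell)}|\nabla h|^2\,ds .$$

By (8), on $B(z_s,\ell)$ we have

$$g_\theta(x)e^{s/(16\ell)}\le Cm(y)e^{-s/(16\ell)}\le Cm(y)(1+|y-z|/\ell)^{-d-3}.$$

Each $y$ lies in $B(z_s,\ell)$ for a set of $s$ of length at most $2\ell$. Hence $g_\theta(x)(b'-b)^2\le CJ$.

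Next, Poincaré's inequality on $B(\theta,1)$ gives

$$(v(\theta)-b')^2\le C\ell^{-d}\int_{B(\theta,1)}|\nabla h|^2 .$$

On this ball $g_\theta(x)\le Ce^{-(R-1)_+^2/2}m(y)$, while $\ell^{-2}(1+|y-z|/\ell)^{d+3}$ is bounded by a polynomial in $R$. Hence $g_\theta(x)(v(\theta)-b')^2\le CJ$, and the claim follows.

*Claim (b). Let $x\in B_z$ and $\theta'=T(x)$, and suppose that $g_\theta(x)\ge m(x)/2$. Then*

$$|v(\theta)-b|\le C_0A,\qquad|v(\theta')-b|\le C_0A,\qquad|v(\theta)-v(\theta')|\le CA\ell\,|\theta-\theta'| .$$

The first two bounds follow from (a) and (2). They imply the third when $|\theta-\theta'|\ge1/(2\ell)$.

Otherwise, let $\xi$ lie on the segment $[\theta,\theta']$ and let $y\in B(\xi,1)$. Then $|y-\theta'|\le1+1/(2\ell)$, whereas $|x-\theta'|\ge r(x)\ge1/\ell-2$. Consequently

$$m(y)\ge g_{\theta'}(y)\ge c\,m(z)\,e^{1/(4\ell^2)} .$$

Also $|y-z|\le C/\ell$ by (2). The exponential factor absorbs every power of $\ell$, so

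$$m(z)|\nabla v(\xi)|^2\le Cm(z)\int_{B(\xi,1)}|\nabla h|^2\le C\ell^2J .$$

Integrating along the segment proves the claim.

*Proof of (7).* Let $x\in B_z$ and $\theta'=T(x)$. Then $m(x)q(x)=\max_\theta Q_\theta$, where $Q_\theta=u_\theta g_\theta(x)-u_{\theta'}m(x)$. There are three cases.

- If $g_\theta(x)\le m(x)/2$, use $u_\theta\le2u_{\theta'}+2(v(\theta)-v(\theta'))^2$. Claim (a), applied to $\theta$ and $\theta'$, gives $Q_\theta\le2g_\theta(x)(v(\theta)-v(\theta'))^2\le CJ$.
- If $g_\theta(x)>m(x)/2$ and $b\le2C_0A$, Claim (b) gives $Q_\theta\le Cm(z)A^2=CJ$.
- It remains to treat $g_\theta(x)>m(x)/2$ and $b>2C_0A$, with $\theta\ne\theta'$.

In the last case $v(\theta)$ and $v(\theta')$ lie in $[b/2,3b/2]$. By (b),

$$\log(u_\theta/u_{\theta'})\le\varepsilon\ell\,|\theta-\theta'|,\qquad\text{where }\varepsilon=CA/b\le C .$$

Let $e$ be the vector of length $\varepsilon\ell$ in the direction of $\theta-\theta'$. The affine function associated with $\theta$ is a minorant of $\psi$, so

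$$\log\frac{u_\theta g_\theta(x)}{u_{\theta'}m(x)}\le\langle\theta-\theta',e\rangle+\log\frac{g_\theta(x)}{m(x)}\le D(x,e).$$

The left side is also at most $\log9$. Therefore $Q_\theta\le Cm(z)b^2D(x,e)$. The function $D(x,\cdot)$ is convex and nonnegative, and $e$ lies in the convex hull of the vectors $\pm d\varepsilon\ell e_i$, where $e_1,\dots,e_d$ is the standard basis. Hence

$$Q_\theta\le Cm(z)\,b^2\sum_{i,\pm}D(x,\pm d\varepsilon\ell e_i).$$

This bound does not depend on $\theta$. By (4), its average over $B_z$ is at most $Cm(z)b^2\varepsilon^2\le CJ$. This proves (7), and hence (i).

The characterization of local admissible estimators follows from (i), (ii) and Proposition 2. ∎

### Proof of Corollary 1

The function (1) is at most one, which gives (i). It decreases when $n$ increases or $\Theta$ shrinks, which gives (iii).

In (ii), the function (1) is bounded below on the cone. Suppose that $h\ge1$ on the unit ball about the apex and that $h$ has compact support. Along each ray, Cauchy–Schwarz gives $\int_1^\infty t^{d-1}(\partial_th)^2dt\ge d-2$. Integrating over the directions of the cone proves transience.

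For (iv), it suffices to show that a posterior mode with maximal risk less than one is local. Let $r\le r_0$. The risk bound gives a fixed $R$ such that every $\theta$ maximizes $w_\cdot f_\cdot(x)$ at some point $x\in B(\theta,R)$. Hence $w_{\theta'}\le Cw_\theta$ whenever $|\theta-\theta'|\le3r_0$. Chaining along a segment gives

$$|\log w_\theta-\log w_{\theta'}|\le C(1+|\theta-\theta'|)\qquad\text{for all }\theta,\theta'.$$

Comparing $T(x)$ with a point of $\Theta$ nearest to $x$ now gives $|T(x)-x|^2\le C(1+|T(x)-x|)$. So $|T(x)-x|$ is bounded. ∎

### Proof of Theorem 2

Take $\tau=1$. For finitely supported $v\ge0$, let

$$\mathcal D(v)=\sum_{\{\theta,\theta'\}}p(\theta,\theta')(v_\theta-v_{\theta'})^2,$$

the sum being over unordered pairs. We prove that

$$K^{-1}\mathcal D(v)\le\Delta(v^2)\le K\mathcal D(v).\tag{9}$$

This suffices. By Dirichlet's principle [18, Chapter 2], the infimum of $\mathcal D(v)$ subject to $v_{\theta_0}=1$ is $c(\theta_0)[1-\mathsf{ret}(\theta_0)]$. Proposition 1 then gives the bounds on $G$. The choice $v=\mathbf 1_{\theta_0}$ gives $\mathcal R(\hat\theta,\theta_0)\ge c(\theta_0)/K$, and the upper bound on the risk is the union bound.

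*Upper bound.* Consider a pair at distance $L$, labeled so that $v_{\theta'}\ge v_\theta$. Write $x=M+se+y$, where $M$ is the midpoint, $e$ is the unit vector pointing from $\theta'$ to $\theta$, and $y\perp e$. Let $\phi$ and $\phi_{d-1}$ be standard normal densities in dimensions $1$ and $d-1$. Then

$$(v_{\theta'}^2f_{\theta'}-v_\theta^2f_\theta)_+=\phi(L/2)\,\phi_{d-1}(y)\,e^{-s^2/2}\,\chi(s),$$

where

$$\chi(s)=\big(v_{\theta'}^2e^{-Ls/2}-v_\theta^2e^{Ls/2}\big)_+,\qquad\int_0^\infty \chi(s)\,ds=\frac2L(v_{\theta'}-v_\theta)^2 .$$

The integrand of $\Delta(v^2)$ is at most the sum of these positive parts over all pairs, each restricted to $s\geq0$. Mills' inequalities give

$$\Phi(-L/2)\le\frac{2\phi(L/2)}L\le\Big(1+\frac4{a^2}\Big)\Phi(-L/2).$$

Hence $\Delta(v^2)\le(1+4/a^2)\mathcal D(v)$.

*Lower bound for direct pairs.* Give a pair at distance $L$ the cost $\lambda(\theta,\theta')=L^2-aL/2$, which is at least $L^2/2$. Call the pair *direct* if

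$$\lambda(\theta,\theta')\le\lambda(\theta,\eta)+\lambda(\eta,\theta')\qquad\text{for every other }\eta\in\Theta .$$

Take a direct pair and such a point $\eta$. Let $L_1\ge L_2$ be the distances from $\eta$ to the two endpoints, and let $\zeta$ be the nearer endpoint. Then

$$L_1^2+L_2^2-L^2\ge\tfrac a2(L_1+L_2-L)\ge0 .$$

This forces $L\le L_1+L_2/2$, and so $L_1^2+L_2^2-L^2\ge aL_2/4$. Equivalently, $|M-\eta|^2-|M-\zeta|^2\ge aL_2/8$. For $|x-M|<a/16$ it follows that

$$|x-\eta|^2-|x-\zeta|^2\ge aL_2/8-2L_2|x-M|>0 .$$

Thus the MLE belongs to $\{\theta,\theta'\}$ throughout $B(M,a/16)$.

These balls are disjoint for distinct direct pairs. If two of them met, the pairs would share an endpoint, and their midpoints would then be at least $a/2$ apart.

Restrict the regret integral to the cylinders $\{0<s<a/32,\ |y|<a/32\}$ inside these balls, where the MLE equals $\theta$. Since $\chi(s)e^{as/2}$ is nonincreasing, the density proportional to $\chi$ on $(0,\infty)$ is stochastically smaller than the exponential density of rate $a/2$. Therefore

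$$\Delta(v^2)\ge\kappa_1\,\mathcal D_{\rm dir}(v),\qquad \kappa_1=\int_{|y|<a/32}\phi_{d-1}(y)\,dy\ \int_0^{a/32}\frac a2\,e^{-as/2-s^2/2}\,ds .\tag{10}$$

Here $\mathcal D_{\rm dir}$ is the part of $\mathcal D$ that comes from direct pairs, and the first integral is $1$ when $d=1$. We have $\kappa_1>0$, and $\kappa_1\to1$ as $a\to\infty$.

*The remaining pairs.* We use the path comparison method of [8]. Join each nondirect pair $\{\theta,\theta'\}$ by a path in $\Theta$ of least total cost. Such a path exists, since $\Theta$ is locally finite and a step of length $L$ costs at least $L^2/2\geq a^2/2$. It has $N\ge2$ steps, all of them direct. By Cauchy–Schwarz, $(v_\theta-v_{\theta'})^2$ is at most $N$ times the sum of the squared increments along the path.

Let $(\eta,\eta')$ be one step, of length $L'$, oriented from $\theta$ to $\theta'$. Let $Q$ be the sum of the squared lengths of the other steps. Minimality gives $\lambda(\theta,\theta')-\lambda(\eta,\eta')\ge Q/2$. Hence $L>L'$ and $L^2-L'^2\ge Q/2$. Also

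$$N\le1+Q/a^2,\qquad Q\ge a\big(|\theta-\eta|+|\theta'-\eta'|\big).$$

Since $\Phi(-t)e^{t^2/2}$ is decreasing,

$$Np(\theta,\theta')\le(1+Q/a^2)e^{-Q/16}p(\eta,\eta')\le\Big(1+\frac{32}{a^2}\Big)e^{-a(|\theta-\eta|+|\theta'-\eta'|)/32}\,p(\eta,\eta').$$

A volume comparison using A3 shows that, for every $\eta\in\Theta$,

$$\sum_\theta e^{-a|\theta-\eta|/32}\le\Sigma:=1+\sum_{j\ge1}(2j+3)^de^{-a^2j/32}.$$

Sum over the pairs whose path uses the step $\{\eta,\eta'\}$, noting that $(\theta,\theta')\ne(\eta,\eta')$. We obtain

$$\mathcal D(v)\le\big[1+(1+32/a^2)(\Sigma^2-1)\big]\mathcal D_{\rm dir}(v).$$

The bracket is finite and tends to $1$ as $a\to\infty$. Together with (10), this proves (9). ∎

### Proof of Corollary 2

We have $\mathsf{eff}_n=1-G/\mathcal R$. By Theorem 2, $G/\mathcal R$ lies between $K^{-1}(1-\mathsf{ret})$ and $K^2(1-\mathsf{ret})$. This gives the first statement.

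On a lattice, the step distribution converges in total variation to the uniform distribution on the shortest vectors. Let $\mathsf{ret}_*$ be the return probability of the limiting walk. Probabilities of return within a fixed number of steps converge, so $\liminf\mathsf{ret}\ge\mathsf{ret}_*$. Keeping only the shortest pairs in Dirichlet's principle gives $\liminf(1-\mathsf{ret})\ge1-\mathsf{ret}_*$. ∎

### Proof of Theorem 3

Let $e_1,\dots,e_d$ now be a basis of the lattice, and put

$$\mathcal D_0(v)=\sum_{\theta,j}(v_{\theta+e_j}-v_\theta)^2 .$$

By Pólya's theorem [19] and Dirichlet's principle, the infimum of $\mathcal D_0(v)$ over finitely supported $v$ with $v_{\theta_0}=1$ is positive if and only if $d\ge3$. The MLE is translation equivariant. Its cells $\{\hat\theta=\theta\}$ are therefore translates of one another that partition $\mathbb R^{nd}$, and they have positive volume.

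(i) Choose a ball $B\subset\mathbb R^{nd}$ that meets the cells of $0,e_1,\dots,e_d$ in positive volume. Since $f$ is positive, continuous and vanishes at infinity, $\hat\theta$ takes values in a finite set $I$ on $B$. For $\theta\in I$, the functions $f_\theta$ are bounded below on $B$, and their logarithms are $\Lambda$-Lipschitz there for some $\Lambda\ge1$.

Let $v\ge0$ have finite support, with $v_{e_j}\ne v_0$. Among the values of $v$ on $I$ lying between $v_0$ and $v_{e_j}$, there are consecutive ones $v_-<v_+$ with

$$v_+-v_-\ge|v_{e_j}-v_0|/|I| .$$

Let $E=\{x\in B:v_{\hat\theta(x)}\ge v_+\}$. Both $E$ and $B\setminus E$ have volume at least $c$.

For $t\le1$, the shell $E_t=\{x\in B\setminus E:\operatorname{dist}(x,E)<t\}$ has volume at least $ct$. This is clear if it fills half of $B\setminus E$. Otherwise it follows from the $L^1$ Poincaré inequality on $B$, applied to $(1-\operatorname{dist}(\cdot,E)/t)_+$.

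For $x\in E_t$, take $x'\in E$ with $|x-x'|<t$. Then $f_{\hat\theta(x')}(x)\ge e^{-2\Lambda t}f_{\hat\theta(x)}(x)$. So the integrand of $\Delta(v^2)$ at $x$ is at least

$$f_{\hat\theta(x)}(x)\,\big[v_+^2(1-2\Lambda t)-v_-^2\big].$$

With $t=(v_+^2-v_-^2)/(4\Lambda v_+^2)$, the contribution of $B$ to $\Delta(v^2)$ is at least

$$c\,(v_+^2-v_-^2)^2/v_+^2\ge c\,(v_{e_j}-v_0)^2 .$$

The same estimate holds on the translates $B+(\theta,\dots,\theta)$, which have bounded overlap. Hence $\Delta(v^2)\ge c\,\mathcal D_0(v)$, and Proposition 1 gives (i).

(ii) Let $u=v^2$ and $\theta'=\theta+z$. On $\{\hat\theta=\theta\}$, the function $(u_{\theta'}f_{\theta'}-u_\theta f_\theta)_+$ is at most $(u_{\theta'}-u_\theta)_+f_{\theta'}$. It vanishes unless $u_{\theta'}f_{\theta'}>u_\theta f_\theta$. Its integral over this cell is therefore zero if $u_{\theta'}\le u_\theta$, and otherwise at most

$$\beta(z)\,(u_{\theta'}-u_\theta)^2/u_{\theta'}\le4\beta(z)(v_{\theta'}-v_\theta)^2 .$$

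Summing over $\theta$ and $z$ gives $\Delta(v^2)\le C\sum_z|z|^2\beta(z)\,\mathcal D_0(v)$. Proposition 1 yields admissibility.

Finally, let $-\log f$ be strongly convex. On the event defining $\beta(z)$,

$$f_z\le\sqrt{f_0f_z}\le C\exp\Big(-c|z|^2-c\sum_i|y_i-z/2|^2\Big).$$

Along every line parallel to $(z,\dots,z)$, the function $\log(f_z/f_0)$ increases at a rate bounded below uniformly in $z\neq0$. So, for $t\le1/2$, the event meets such a line in a set of length at most $Ct$. For $t>1/2$ we simply integrate the displayed bound. It follows that $\beta(z)\le Ce^{-c|z|^2}$. ∎

### Proof of Theorem 4

The coordinate sums are sufficient. Let $f_k$ be the Poisson mass function with mean $nk$, and put $\lambda_k=\log(1+1/k)$. Then

$$\frac{f_{k+1}(s)}{f_k(s)}=e^{\lambda_k(s-t_k)},\qquad t_k=\frac n{\lambda_k}=n\Big(k+\frac12\Big)-\varepsilon_k,\qquad0<\varepsilon_k=O(1/k).$$

The thresholds $t_k$ are irrational and increasing. In each coordinate, the MLE $T(s)$ equals $k$ exactly when $t_{k-1}<s<t_k$, where $t_0=-\infty$. Each cell contains $nk$ and has $O(1)$ points. We use the standard bounds $f_k\le Ck^{-1/2}$ and $f_k(s)\ge ck^{-1/2}$ for $nk\le s\le nk+n$. Constants may depend on $n$.

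*Odd $n$.* Choose $k_0$ such that $\varepsilon_k<1/2$ for $k\ge k_0$, and let $w_k=\max(k,k_0)^{-1/2}$. These weights move $t_k$ to $t_k+1/2$ for $k\ge k_0$. Since $n(k+1/2)$ is a half-integer, no integer is crossed. Hence $T$ is also the posterior mode for $w$.

Let $\pi_\theta=\prod_jw_{\theta_j}$ on $\{1,\dots,N\}^d$, and $\pi_\theta=0$ elsewhere. The maximum in the regret factorizes over the coordinates, giving

$$\Delta(\pi)=(M_N+b_N)^d-M_N^d,$$

where

$$M_N=\sum_{k\le N}w_k\,\mathbb P_k(T=k)=O(\log N),\qquad b_N=w_N\,\mathbb P_N(T>N)=O(N^{-1/2}).$$

So $\Delta(\pi)\to0$ as $N\to\infty$, while each $\pi_{\theta_0}$ is eventually a positive constant. The MLE is admissible by Proposition 1.

*Even $n$, $d=1$.* Take the summable prior $\pi_k=\min(1,N^2/k^2)$. It moves $t_k$ to $t_k+2$ for $k\ge N$. Its posterior mode $T'$ equals $T$ when $T\le N$, and otherwise satisfies $T'\geq N$ and $0\le T-T'\le C$. The regret at a point $s$ with $T=T(s)>N$ is at most

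$$(\pi_{T'}-\pi_T)f_{T'}(s)\le CN^2T^{-7/2}.$$

Hence $\Delta(\pi)=O(N^{-1/2})$, and the MLE is admissible.

*Even $n$, $d=2$.* Now $s_k=n(k+1/2)$ is an integer, and $T(s_k)=k+1$. Put $\gamma_k=\exp\sum_{i<k}\lambda_i\varepsilon_i$. This sequence is bounded, is at least one, and satisfies

$$f_{k+1}(s_k)/\gamma_{k+1}=f_k(s_k)/\gamma_k .$$

Given a finitely supported $\pi$, set $V_\theta=\pi_\theta\gamma_{\theta_1}\gamma_{\theta_2}$. At the sample point $(s_{\theta_1},n\theta_2)$ the MLE is $\theta+e_1$, where $e_1,e_2$ is the standard basis. Comparison with $\theta$ shows that the regret at this point is at least

$$c\,(\theta_1\theta_2)^{-1/2}(V_\theta-V_{\theta+e_1})_+ .$$

The points $(n\theta_1,s_{\theta_2})$ give the same bound with $e_2$. All these sample points are distinct, so

$$\Delta(\pi)\ge c\sum_{\theta}\sum_{j=1}^2(\theta_1\theta_2)^{-1/2}(V_\theta-V_{\theta+e_j})_+ .\tag{11}$$

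As in [17], run Pólya's urn from $(1,1)$, moving from $\theta$ to $\theta+e_j$ with probability $\theta_j/(\theta_1+\theta_2)$. It visits $\theta$ with probability

$$(\theta_1+\theta_2-1)^{-1}\le(\theta_1\theta_2)^{-1/2}.$$

Along every trajectory $V$ eventually vanishes, so its decreases add up to at least $V_{(1,1)}=\pi_{(1,1)}$. Taking expectations and using (11) gives $\Delta(\pi)\ge c\,\pi_{(1,1)}$. By Proposition 1, the MLE is inadmissible.

*Even $n$, $d>2$.* Improve the MLE of the first two coordinates and leave the others unchanged. The success probabilities of the two blocks multiply and are positive, so the resulting estimator dominates the MLE. ∎

The standard facts on Poincaré inequalities and convex functions used above can be found in [1] and [2].
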